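\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\R}{\mathbb{R}}

\title[Endpoint restriction for quadratic surfaces]{Endpoint Stein--Tomas estimates for quadratic surfaces of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the endpoint Stein--Tomas estimate for every quadratic surface that satisfies the Christ--Mockenhaupt condition, in every dimension and codimension. This includes the borderline case in codimension $2$ left open in Christ's 1982 thesis, where the discriminant of the pencil has a real root of multiplicity equal to half its degree. For quadratic surfaces of codimension $2$, degenerate or not, we show that the $L^2\to L^q$ norm of the extension operator is comparable to the lower bound given by Knapp examples, uniformly in the coefficients. Consequently the critical exponent is always attained, and it can be read off the Smith form of the pencil. The proofs replace the weak $L^1$ norm of the dispersive kernel, which can be infinite, by an iterated weak norm. We control the latter by o-minimality in general, and by a domination lemma for pairs of symmetric matrices in codimension $2$.
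\end{abstract}

\maketitle

\section{Introduction}
The Fourier extension operator associated to real quadratic forms $\bm{Q}=(Q_1,\ldots,Q_k)$ on $\R^d$ is
\[ Ef(x,t):=\int_{\R^d} e^{i(x\cdot\xi+t\cdot\bm{Q}(\xi))}f(\xi)\,d\xi,\qquad (x,t)\in\R^d\times\R^k. \]
Let $B$ be the unit ball of $\R^d$ and let $N_q\in(0,\infty]$ be the best constant in
\begin{equation}\label{eq:extension}
\|Ef\|_{L^q(\R^{d+k})}\le N_q\|f\|_{L^2},\qquad \operatorname{supp}f\subset B.
\end{equation}
Parabolic rescaling shows that $N_q$ can be finite only if
\[ q\ge q_0:=2+\frac{4k}{d}. \]
We write $Q_j(\xi)=\frac12\langle A_j\xi,\xi\rangle$ with $A_j$ symmetric, and set
\[ A(t):=t_1A_1+\cdots+t_kA_k,\qquad \Delta(t):=\det A(t). \]
The classical curvature hypothesis for \eqref{eq:extension} is the \emph{Christ--Mockenhaupt condition}
\begin{equation}\label{eq:CM}
\int_{\mathbb{S}^{k-1}}|\Delta(\omega)|^{-\gamma}\,d\omega<\infty\qquad\text{for every }0<\gamma<k/d.\tag{CM}
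\end{equation}
The earlier results closest to ours are the following.
\begin{enumerate}[i)]
\item For $k=1$, condition \eqref{eq:CM} says that $Q_1$ is non-degenerate. The finiteness of $N_{q_0}$ is then the theorem of Tomas, Stein and Strichartz \cite{Tomas,Strichartz}.
\item For $k=2$, it says that the binary form $\Delta$ is non-zero and that its roots have multiplicity at most $d/2$. Christ \cite{Christ} proved that $N_q<\infty$ for all $q>q_0$ exactly when this holds. He also reached $q=q_0$, except when some root has multiplicity equal to $d/2$. See \cite[Section 2.1]{DMV} for an account.
\item Mockenhaupt \cite{Mockenhaupt} showed in every codimension that \eqref{eq:CM} gives the range $q>q_0$, and treated degenerate quadratic surfaces as well. The argument reaches $q_0$ when the integral in \eqref{eq:CM} also converges at $\gamma=k/d$.
\item Gressman \cite{Gressman} constructed an affine invariant measure on submanifolds of any codimension. Dendrinos, Mustata and Vitturi \cite{DMV} call a surface \emph{well-curved} if its affine density does not vanish, and proved that for $k=2$ this is equivalent to Christ's condition on the roots. Cao, Li, Miao and Pang \cite{CLMP} compare these and other non-degeneracy conditions in general codimension.
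\end{enumerate}
These results leave open whether \eqref{eq:CM} alone implies $N_{q_0}<\infty$. The usual $TT^*$ argument needs $|\Delta|^{-k/d}\in L^{1,\infty}(\R^k)$. When the integral in \eqref{eq:CM} diverges at $\gamma=k/d$, polar coordinates show that every superlevel set of this function has infinite measure. We will prove that the endpoint estimate holds nonetheless.

We will also compare $N_q$ with the lower bound that comes from Knapp examples. Let $\mu$ be the push-forward of Lebesgue measure on $B$ under $\xi\mapsto(\xi,\bm{Q}(\xi))$, and let
\[ O_q:=\sup\Big\{\frac{\mu(K)}{|K|^{2/q}}: K\subset\R^{d+k}\text{ a convex body}\Big\}. \]
The finiteness of $O_q$ is D.~Oberlin's curvature condition \cite{Oberlin03}, and it is necessary for \eqref{eq:extension}.

\subsection{Main results}
Our first result answers the question above.

\begin{theorem}[the endpoint under \eqref{eq:CM}]\label{thm:CM}
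Let $d,k\ge1$ and suppose that $\bm{Q}$ satisfies \eqref{eq:CM}. Then
\[ \|Ef\|_{L^{2+4k/d}(\R^{d+k})}\lesssim_{\bm{Q}}\|f\|_{L^2(\R^d)}. \]
More generally, $\|Ef\|_{L^p_t(L^r_x)}\lesssim_{\bm{Q},p,r}\|f\|_{L^2(\R^d)}$ whenever
\[ 2<p<\infty,\qquad 2<r\le\infty,\qquad \frac{2k}{p}+\frac dr=\frac d2. \]
\end{theorem}

\begin{example}
Let $d=2m$ and
\[ Q_1=\sum_{j\le m}\xi_j^2,\qquad Q_2=\sum_{j\le m}a_j\xi_j^2+\sum_{j>m}\xi_j^2. \]
Then $\Delta$ is a multiple of $t_2^m\prod_{j\le m}(t_1+a_jt_2)$, so this is Christ's borderline case. If the $a_j$ are all equal, the surface is a product of two paraboloids and Minkowski's inequality gives the endpoint $q_0=2+4/m$. Theorem \ref{thm:CM} gives it for all $a_j$.

For an example with $k=3$, let $A(t)$ consist of $m$ diagonal copies of a $3\times3$ symmetric matrix of linear forms whose determinant is a non-singular cubic. Then \eqref{eq:CM} holds, and the integral diverges at $\gamma=k/d=1/m$ because a cubic has real zeros.
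\end{example}

Theorem \ref{thm:CM} is a special case of a statement about all quadratic surfaces. Put
\[ \Lambda(t):=\det(I+A(t)^2)^{1/2},\qquad \gamma_*:=\inf\Big\{\gamma>0:\int_{\R^k}\Lambda^{-\gamma}\,dt<\infty\Big\}. \]
If the forms are linearly independent then
\begin{equation}\label{eq:growth}
1+|t|\lesssim_{\bm{Q}}\Lambda(t)\lesssim_{\bm{Q}}(1+|t|)^d,
\end{equation}
so that $k/d\le\gamma_*\le k$.

\begin{theorem}[general quadratic surfaces]\label{thm:general}
If $Q_1,\ldots,Q_k$ are linearly independent, then $N_q<\infty$ for every $q\ge2+4\gamma_*$.
\end{theorem}

The open range $q>2+4\gamma_*$ is what the argument of Christ and Mockenhaupt yields; the new assertion is the case of equality. In codimension $2$, and for diagonal systems in any codimension, we can identify the size of $N_q$ itself.

\begin{theorem}[uniform estimates]\label{thm:uniform}
Suppose that $k=2$, or that $A_1,\ldots,A_k$ commute. Then for every $2<q<\infty$
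\[ N_q^2\sim_{d,k,q}O_q. \]
In particular, \eqref{eq:extension} holds if and only if Oberlin's condition does.
\end{theorem}

No curvature is assumed here, and the constants do not depend on the forms. At $q=q_0$ the theorem becomes an affine invariant inequality. Let $|X\wedge Y|$ be the area of the parallelogram spanned by two matrices, measured in the Hilbert--Schmidt inner product, and set
\[ \kappa:=\inf_{M\in SL(\R^d)}|MA_1M^\top\wedge MA_2M^\top|^{d/(d+4)}. \]
Up to a dimensional constant, $\kappa\,d\xi$ is Gressman's measure on the surface; see \cite[Section 3.1]{DMV}.

\begin{corollary}[affine Stein--Tomas inequality in codimension $2$]\label{cor:affine}
For every pair of quadratic forms on $\R^d$,
\[ \|E\|_{L^2(\R^d)\to L^{2+8/d}(\R^{d+2})}\sim_d\kappa^{-1/2}. \]
Thus the endpoint estimate holds if and only if the surface is well-curved.
\end{corollary}

Our last result gives the exact range for all pairs, including the flat ones ($\kappa=0$). Let $k=2$ and $\rho:=\max_t\operatorname{rank}A(t)$. For $\omega\in\mathbb{S}^1$, let $0\le e_1(\omega)\le\cdots\le e_\rho(\omega)$ be the exponents in the local Smith form of $s\mapsto A(\omega+s\omega^\perp)$ at $s=0$. Equivalently, $e_1+\cdots+e_j$ is the least order of vanishing at $s=0$ of a $j\times j$ minor. These integers are all zero except at finitely many $\omega$.

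\begin{theorem}[the exact range in codimension $2$]\label{thm:flat}
Let $Q_1,Q_2$ be linearly independent and let $q>2$. Then $N_q<\infty$ if and only if
\[ q\ge 2+4\max_{\omega\in\mathbb{S}^1}\ \max_{0\le b\le1}\ \frac{2-b}{\sum_{i=1}^{\rho}(1-b\,e_i(\omega))_+}. \]
\end{theorem}

Our results have two limitations. They concern quadratic surfaces only, and for $k\ge3$ the exponent in Theorem \ref{thm:general} is not always optimal (see Remark \ref{rem:veronese}). In particular, we do not obtain the endpoint for well-curved surfaces of codimension at least $3$ that fail \eqref{eq:CM}.

\subsection{Structure of the paper}
Section \ref{sec:fractional} reduces \eqref{eq:extension} to a convolution inequality on $\R^k$ and introduces the iterated weak norm. Section \ref{sec:knapp} describes the Knapp examples and proves the lemma on pairs of matrices. In Section \ref{sec:proofs} we deduce Theorems \ref{thm:CM}--\ref{thm:uniform} and Corollary \ref{cor:affine} from two estimates for $\Lambda$, which are proven in Section \ref{sec:determinant}. Section \ref{sec:flat} contains the proof of Theorem \ref{thm:flat}.

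\subsection*{Notation}
We write $a\lesssim b$ for $a\le Cb$, and $a\sim b$ when also $b\lesssim a$. Constants may always depend on $d$, $k$ and the Lebesgue exponents; further dependence is shown by subscripts or stated. For symmetric matrices, $X\le Y$ and $X\lesssim Y$ refer to the order of quadratic forms. The operator norm of a matrix is $\|X\|$, and the Lebesgue measure of a set is $|K|$.

\section{Fractional integration and iterated weak norms}\label{sec:fractional}
For $2<p<\infty$ and a Borel function $W\ge0$ on $\R^k$, let $\mathcal{C}_p(W)$ be the norm of
\[ g\mapsto W^{2/p}*g \]
as an operator from $L^{p'}(\R^k)$ to $L^p(\R^k)$. This quantity is increasing in $W$ and homogeneous of degree $2/p$. It is unchanged when $W$ is composed with a volume-preserving linear map, and it is subadditive because $2/p<1$.

\subsection{Reduction to a scalar kernel}
The following is the standard $TT^*$ argument, in the form used by Ginibre and Velo \cite{GinibreVelo} when $k=1$.

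\begin{lemma}\label{lem:TT}
Let $2<p<\infty$, $2<r\le\infty$ and $\gamma=\frac p2\big(\frac12-\frac1r\big)$. For $f$ supported in $B$,
\[ \|Ef\|_{L^p_t(L^r_x)}^2\lesssim\mathcal{C}_p(\Lambda^{-\gamma})\,\|f\|_{L^2}^2. \]
In particular $N_q^2\lesssim\mathcal{C}_q(\Lambda^{-(q-2)/4})$.
\end{lemma}

\begin{proof}
Let $U(t)h:=E(e^{-|\xi|^2/4}h)(\cdot,t)$. It suffices to bound $h\mapsto U(t)h$ from $L^2(\R^d)$ to $L^p_t(L^r_x)$. The operator $U(t)U(s)^*$ is convolution with
\[ \int_{\R^d}e^{ix\cdot\xi-\frac12\langle(I-iA(t-s))\xi,\xi\rangle}\,d\xi. \]
Diagonalising $A(t-s)$, we see that this Gaussian integral has modulus at most $(2\pi)^{d/2}\Lambda(t-s)^{-1/2}$. By Plancherel's theorem, $U(t)U(s)^*$ is also uniformly bounded on $L^2$. Interpolation gives
\[ \|U(t)U(s)^*\|_{L^{r'}\to L^r}\lesssim\Lambda(t-s)^{-(1/2-1/r)}=\Lambda(t-s)^{-2\gamma/p}. \]
Hence, for a test function $F$ and $g(t):=\|F(\cdot,t)\|_{L^{r'}}$,
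\begin{align*}
\Big\|\int U(t)^*F(\cdot,t)\,dt\Big\|_{L^2}^2&\lesssim\iint\Lambda(t-s)^{-2\gamma/p}g(t)g(s)\,ds\,dt\\
&\le\mathcal{C}_p(\Lambda^{-\gamma})\|g\|_{L^{p'}}^2.
\end{align*}
The lemma follows by duality.
\end{proof}

\subsection{The iterated weak norm}
For $w\ge0$ on $\R$, we write $\|w\|_{L^{1,\infty}}=\sup_{\lambda>0}\lambda|\{w>\lambda\}|$.

\begin{definition}
Given a Borel function $W\ge0$ on $\R^k$, set $W^{(k)}:=W$ and
\[ W^{(j-1)}(t_1,\ldots,t_{j-1}):=\|W^{(j)}(t_1,\ldots,t_{j-1},\cdot)\|_{L^{1,\infty}(\R)},\qquad j=k,\ldots,1. \]
The \emph{iterated weak norm} of $W$ is the number $[W]:=W^{(0)}$.
\end{definition}

The supremum may be taken over rational $\lambda$, so each $W^{(j)}$ is Borel. By Chebyshev's inequality and Tonelli's theorem,
\begin{equation}\label{eq:chebyshev}
[W]\le\|W\|_{L^1}.
\end{equation}
The model to keep in mind is
\begin{equation}\label{eq:model}
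\big[\,|t_1\cdots t_k|^{-1}\big]=2^k,
\end{equation}
although this function is not in $L^{1,\infty}(\R^k)$ when $k\ge2$. The classical proof of the Hardy--Littlewood--Sobolev inequality for product kernels (compare \cite{BenedekPanzone}) uses nothing about the kernel except this norm.

\begin{lemma}\label{lem:young}
For $2<p<\infty$ we have $\mathcal{C}_p(W)\lesssim[W]^{2/p}$.
\end{lemma}

\begin{proof}
For $k=1$ this is the weak Young inequality $L^{p/2,\infty}*L^{p'}\subset L^p$. For $k\ge2$, write $t=(t',t_k)$. Minkowski's inequality and the case $k=1$ give
\begin{align*}
\|(W^{2/p}*g)(t',\cdot)\|_{L^p(\R)}&\le\int_{\R^{k-1}}\|W(s',\cdot)^{2/p}*g(t'-s',\cdot)\|_{L^p(\R)}\,ds'\\
&\lesssim\int_{\R^{k-1}}W^{(k-1)}(s')^{2/p}\,\|g(t'-s',\cdot)\|_{L^{p'}(\R)}\,ds'.
\end{align*}
Taking the $L^p$ norm in $t'$, we obtain $\mathcal{C}_p(W)\lesssim\mathcal{C}_p(W^{(k-1)})$. Since $[W^{(k-1)}]=[W]$, the claim follows by induction.
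\end{proof}

\section{Knapp examples and pairs of symmetric matrices}\label{sec:knapp}
\subsection{Knapp pairs}
We will only need Knapp examples of the following special shape.

\begin{definition}
A \emph{Knapp pair} $(H,P)$ consists of a symmetric $d\times d$ matrix $H\ge I$ and a parallelepiped $P\subset\R^k$ of positive volume, centred at the origin, such that
\[ -H\le A(t)\le H\qquad\text{for all }t\in P. \]
For $2<q<\infty$ we let $K_q:=\sup|P|(\det H)^{-(q-2)/4}$, where the supremum is over all Knapp pairs.
\end{definition}

\begin{lemma}\label{lem:knapp}
For every $\bm{Q}$ and $2<q<\infty$ we have $K_q^{2/q}\lesssim O_q\lesssim N_q^2$.
\end{lemma}

\begin{proof}
Let $(H,P)$ be a Knapp pair. The ellipsoid $\mathcal{E}:=\{\xi:\langle H\xi,\xi\rangle\le1\}$ lies in $B$. For $\xi\in\mathcal{E}$ and $t\in P$ we have $|t\cdot\bm{Q}(\xi)|\le1$, so $\bm{Q}(\mathcal{E})$ lies in the polar body $P^\circ$, whose volume is $\sim|P|^{-1}$. Testing on $K=\mathcal{E}\times P^\circ$ gives
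\[ O_q\gtrsim|\mathcal{E}|^{1-2/q}|P|^{2/q}\sim\big(|P|(\det H)^{-(q-2)/4}\big)^{2/q}. \]

Now let $K$ be any convex body. By John's theorem, $K\subset\zeta+R$ for a point $\zeta$ and a parallelepiped $R$ centred at the origin with $|R|\lesssim|K|$. Let $f$ be the characteristic function of $\{\xi\in B:(\xi,\bm{Q}(\xi))\in K\}$. Then $\|f\|_{L^2}^2=\mu(K)$, and $|Ef|\ge\cos(1)\mu(K)$ on $R^\circ$. Therefore $\mu(K)|K|^{-1/q}\lesssim N_q\,\mu(K)^{1/2}$.
\end{proof}

\subsection{Dominating two matrices at once}
A single symmetric matrix $X$ is dominated by $(I+X^2)^{1/2}$. To produce good Knapp pairs when $k=2$, we need a common majorant of two matrices whose determinant is no larger than those found along their pencil. We will use the Cauchy--Binet identity
\begin{equation}\label{eq:CB}
\det(I+X^2)=\sum_{|J|=|J'|}(\det X_{J,J'})^2,
\end{equation}
where $X$ is real symmetric and the sum runs over all its minors, the empty minor being $1$.

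\begin{lemma}\label{lem:pair}
Let $X,Y$ be real symmetric $d\times d$ matrices and let
\[ \lambda:=\max_{-1\le c\le1}\det\big(I+(X+cY)^2\big)^{1/2}. \]
Then there is a symmetric matrix $H$ such that
\[ H\ge I,\qquad H\ge\pm X,\qquad H\ge\pm Y,\qquad \det H\lesssim_d\lambda. \]
\end{lemma}

\begin{proof}
All constants in this proof depend only on $d$.

\emph{Step 1: a perturbation with bounded resolvent.} Consider the polynomial
\[ F(c,D):=\det(X+cY+D) \]
in the scalar $c$ and the entries of a $d\times d$ matrix $D$, not necessarily symmetric. Let $\lambda_0>0$ be the maximum of $|F|$ over real $c,D$ with $|c|\le1$ and $\|D\|\le1$, and let it be attained at $(c_0,D_0)$. Expanding $F$ in minors of $X+cY$ and using \eqref{eq:CB}, we get $\lambda_0\lesssim\lambda$. Put
\[ Z:=X+c_0Y+D_0,\qquad\text{so that}\quad|\det Z|=\lambda_0. \]
All norms on the polynomials of degree at most $d$ are equivalent. Hence the first derivatives of $F$ are $O(\lambda_0)$ at $(c,D_0)$ for every complex $c$ with $|c|\le2$. It follows that, for some $\delta=\delta(d)\in(0,1)$,
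\[ |\det(Z+zY)|\ge\lambda_0/2\qquad\text{for all }z\in\mathbb{C}\text{ with }|z|\le\delta. \]
The cofactors of $Z+zY$ are the derivatives of $F$ in the entries of $D$, so they too are $O(\lambda_0)$. By Cramer's rule, $\|(Z+zY)^{-1}\|\lesssim1$ for $|z|\le\delta$. The Taylor coefficients of this function at $z=0$ are $(-Z^{-1}Y)^jZ^{-1}$. With $T:=\frac\delta2Z^{-1}Y$, Cauchy's inequalities therefore give
\[ \|T^jZ^{-1}\|\lesssim2^{-j},\qquad j\ge0. \]

\emph{Step 2: a bound with two different norms.} Define the positive definite matrix
\[ G:=\sum_{j\ge0}(T^jZ^{-1})(T^jZ^{-1})^\top. \]
By Step 1, $G\lesssim I$. The term $j=0$ shows that $ZGZ^\top\ge I$, and shifting the index shows that $TGT^\top\le G$. Put
\[ H_1:=G^{-1},\qquad H_2:=ZGZ^\top,\qquad\text{so that}\quad\det H_1\det H_2=\lambda_0^2. \]
We claim that $SGS^\top\lesssim H_2$ for $S=Z,Y,D_0,I$. For $S=Z$ this is an equality. For $S=Y=\frac2\delta ZT$ it follows from $TGT^\top\le G$. For $S=D_0$ and $S=I$ we have $SGS^\top\lesssim I\le H_2$. By the Cauchy--Schwarz inequality, these four matrices satisfy
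\begin{equation}\label{eq:twonorms}
|\langle Su,v\rangle|\lesssim\langle H_1u,u\rangle^{1/2}\langle H_2v,v\rangle^{1/2},\qquad u,v\in\R^d.
\end{equation}
By linearity, so does $X=Z-c_0Y-D_0$.

\emph{Step 3: symmetrisation.} Choose a basis $w_1,\ldots,w_d$ of determinant $1$ that is orthogonal for both $H_1$ and $H_2$, and let
\[ h_i:=\langle H_1w_i,w_i\rangle^{1/2}\langle H_2w_i,w_i\rangle^{1/2}. \]
Then $\prod_ih_i=\lambda_0$. Let $S$ be one of $X,Y,I$. Since $S$ is symmetric, we may apply \eqref{eq:twonorms} to both $(w_i,w_j)$ and $(w_j,w_i)$ and take the geometric mean. This gives $|\langle Sw_i,w_j\rangle|\lesssim(h_ih_j)^{1/2}$. For $\xi=\sum_ic_iw_i$ we conclude that
\[ |\langle S\xi,\xi\rangle|\lesssim\sum_ih_ic_i^2=:\langle H_0\xi,\xi\rangle. \]
As $\det H_0=\lambda_0\lesssim\lambda$, a large constant multiple of $H_0$ has the required properties.
\end{proof}

\begin{remark}
Lemma \ref{lem:pair} is a metric analogue of the fact that the commutative and non-commutative ranks of a pencil agree \cite{AtkinsonStephens}. The series defining $G$ plays the part of the Wong sequence in the algebraic theory; see \cite{IKQS}.
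\end{remark}

\section{Proof of Theorems \ref{thm:CM}, \ref{thm:general} and \ref{thm:uniform}}\label{sec:proofs}
We use the next two propositions, whose proofs are given in Section \ref{sec:determinant}.

\begin{proposition}\label{prop:critical}
If the forms are linearly independent, then
\[ \sup_{R\ge1}\big[\Lambda^{-\gamma_*}\mathbf{1}_{\{|t|\le R\}}\big]<\infty. \]
\end{proposition}

\begin{proposition}\label{prop:pointwise}
Suppose that $k=2$, or that $A_1,\ldots,A_k$ commute. There is a set $\mathcal{L}$ of $O(1)$ non-zero real linear forms on $\R^k$ such that, for every $2<q<\infty$ and almost every $t$,
\begin{equation}\label{eq:pointwise}
\Lambda(t)^{-(q-2)/4}\lesssim K_q\sum_{\ell_1,\ldots,\ell_k\in\mathcal{L}}\frac{|\det(\ell_1,\ldots,\ell_k)|}{|\ell_1(t)\cdots\ell_k(t)|}.
\end{equation}
\end{proposition}

\subsection{Arbitrary codimension}
Since $\Lambda\ge1$, Proposition \ref{prop:critical}, Lemma \ref{lem:young} and monotone convergence show that
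\begin{equation}\label{eq:finite}
\mathcal{C}_p(\Lambda^{-\gamma})<\infty\qquad\text{for all }\gamma\ge\gamma_*\text{ and }2<p<\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:general}]
The case $q=\infty$ is trivial. Otherwise, apply Lemma \ref{lem:TT} and \eqref{eq:finite} with $p=r=q$ and $\gamma=(q-2)/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CM}]
We first check that \eqref{eq:CM} forces linear independence. This is clear if $k=1$. If $k\ge2$ and $A(\omega_0)=0$ for a unit vector $\omega_0$, then $|\Delta(\omega)|\lesssim_{\bm{Q}}|\omega-\omega_0|^d$. The integral in \eqref{eq:CM} would then diverge at $\gamma=(k-1)/d$.

Next we show that $\gamma_*=k/d$. Given $\gamma>k/d$, choose $0<\gamma'<k/d$ so close to $k/d$ that $d\gamma'+(\gamma-\gamma')>k$. From $\Lambda\ge|\Delta|$ and \eqref{eq:growth} we get
\[ \Lambda(t)^{-\gamma}\lesssim_{\bm{Q},\gamma}|\Delta(t)|^{-\gamma'}|t|^{-(\gamma-\gamma')}. \]
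By \eqref{eq:CM} and polar coordinates, the right-hand side is integrable on $\{|t|\ge1\}$. Hence $\gamma_*\le k/d$, and we already know the reverse inequality.

The relation between $p$ and $r$ in the theorem says exactly that $\frac p2\big(\frac12-\frac1r\big)=k/d$. Lemma \ref{lem:TT} and \eqref{eq:finite} therefore give the estimate for $f$ supported in $B$. The same relation makes the estimate invariant under $f\mapsto f(R\,\cdot)$, because
\[ E[f(R\,\cdot)](x,t)=R^{-d}Ef(x/R,t/R^2). \]
So it holds with the same constant for all compactly supported $f$, and by density on $L^2(\R^d)$.
\end{proof}

\subsection{Uniform estimates}
\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Consider a non-zero summand in \eqref{eq:pointwise}. The change of variables
\[ u_i=|\det(\ell_1,\ldots,\ell_k)|^{-1/k}\ell_i(t) \]
preserves volume and turns this summand into $|u_1\cdots u_k|^{-1}$. By \eqref{eq:model} and Lemma \ref{lem:young}, the value of $\mathcal{C}_q$ on it is $O(1)$. Lemma \ref{lem:TT} and the subadditivity of $\mathcal{C}_q$ then give $N_q^2\lesssim K_q^{2/q}$. Together with Lemma \ref{lem:knapp}, this proves
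\begin{equation}\label{eq:equivalence}
N_q^2\sim O_q\sim K_q^{2/q},
\end{equation}
as required.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:affine}]
Let $q=2+8/d$. By the rescaling above, the norm in question equals $N_q$. The quantity $|P|(\det H)^{-2/d}$ is invariant under $(H,P)\mapsto(sH,sP)$ for $s>0$. In the definition of $K_q$ we may therefore replace the condition $H\ge I$ by $H>0$ and $\det H=1$.

With $M=H^{-1/2}$, the remaining condition is that $\|MA(t)M^\top\|\le1$ on $P$. The operator and Hilbert--Schmidt norms are comparable, so the supremum of the areas of such $P$ is comparable to
\[ |MA_1M^\top\wedge MA_2M^\top|^{-1}. \]
This expression does not change when $M$ is multiplied on the left by an orthogonal matrix. By polar decomposition, its supremum over positive $M$ of determinant $1$ is its supremum over $SL(\R^d)$. Thus $K_q\sim\kappa^{-(d+4)/d}$. Since $2/q=d/(d+4)$, \eqref{eq:equivalence} gives $N_q^2\sim\kappa^{-1}$.
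\end{proof}

\section{Estimates for the determinant}\label{sec:determinant}
\subsection{The critical power}
The integral of $\Lambda^{-\gamma_*}$ over a ball of radius $R$ may grow like a power of $\log R$. The iterated weak norm is built only from lengths of intervals and suprema, and we will see that these operations cannot create a logarithm.

We call a set or a function \emph{definable} if it is first-order definable, with real parameters, in the ordered field $\R$ expanded by all the power functions $x\mapsto x^a$ ($x>0$, $a\in\R$). Miller \cite{Miller} proved that this structure is o-minimal and polynomially bounded. We use two consequences.
\begin{enumerate}[(a)]
\item If $S\subset\R^m\times\R$ is definable, there is an integer $n$ such that every fibre $S_y\subset\R$ is a union of at most $n$ points and intervals \cite[Chapter 3]{vandenDries}.
\item If $\Phi:[1,\infty)\to\R$ is definable, then either $\Phi(R)=0$ for all large $R$, or $R^{-a}\Phi(R)$ tends to a finite non-zero limit as $R\to\infty$ for some $a\in\R$ \cite{Miller}.
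\end{enumerate}
For Theorem \ref{thm:CM} the exponent $\gamma_*=k/d$ is rational, and only the classical semialgebraic versions of these facts are needed.

\begin{lemma}\label{lem:definable}
Let $w:\R^m\times\R\to[0,\infty)$ be definable, and suppose that each $w(y,\cdot)$ is bounded and has bounded support. Then $y\mapsto\|w(y,\cdot)\|_{L^{1,\infty}}$ is definable.
\end{lemma}

\begin{proof}
Apply (a) to the sets $S_{y,\lambda}:=\{s:w(y,s)>\lambda\}$ with $\lambda>0$, and let $n$ be the resulting integer. Then $\|w(y,\cdot)\|_{L^{1,\infty}}$ is the supremum of
\[ \lambda\sum_{i=1}^n(b_i-a_i) \]
over all $\lambda>0$ and $a_1\le b_1\le\cdots\le a_n\le b_n$ such that each open interval $(a_i,b_i)$ is contained in $S_{y,\lambda}$. This is a first-order description.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:critical}]
The function $W_R(t):=\Lambda(t)^{-\gamma_*}\mathbf{1}_{\{|t|\le R\}}$ is definable in $(R,t)$. For fixed $R$ it is bounded and has bounded support, and the same is then true of every $W_R^{(j)}$. Applying Lemma \ref{lem:definable} $k$ times, we find that the non-decreasing function
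\[ \Phi(R):=[W_R] \]
is definable. By \eqref{eq:chebyshev}, \eqref{eq:growth} and the definition of $\gamma_*$, for every $\varepsilon>0$ and $R\ge1$,
\[ \Phi(R)\le\int_{|t|\le R}\Lambda^{-\gamma_*}\,dt\le\Big(\sup_{|t|\le R}\Lambda^\varepsilon\Big)\int_{\R^k}\Lambda^{-\gamma_*-\varepsilon}\,dt\lesssim_{\bm{Q},\varepsilon}R^{d\varepsilon}. \]
Therefore the exponent $a$ in (b) cannot be positive, and $\Phi$ is bounded.
\end{proof}

\begin{remark}
For hypersurfaces in $\R^3$, Ikromov and M\"uller \cite{IkromovMuller} obtained endpoint restriction estimates in spite of a logarithmic loss in Fourier decay, by means of Littlewood--Paley theory. The argument above needs no decomposition of the surface.
\end{remark}

\subsection{The pointwise estimate}
\begin{proof}[Proof of Proposition \ref{prop:pointwise}]
We first choose a set $\mathcal{L}$ of $O(1)$ non-zero linear forms, containing the coordinate functions, such that
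\begin{equation}\label{eq:monotone}
|\ell(t')|\le|\ell(t)|\ \text{ for all }\ell\in\mathcal{L}\quad\Longrightarrow\quad\Lambda(t')\le\Lambda(t).
\end{equation}
If the $A_j$ commute, then $A(t)$ is diagonal in a fixed orthonormal basis, and we include its non-zero diagonal entries in $\mathcal{L}$. If $k=2$, every non-constant minor of $A(t)$ is a binary form, hence a product of complex linear forms. We fix such a factorisation of each, and include the non-zero real and imaginary parts of all the factors. In both cases \eqref{eq:monotone} follows from \eqref{eq:CB}.

Fix $t$ at which no element of $\mathcal{L}$ vanishes, and choose $\ell_1,\ldots,\ell_k\in\mathcal{L}$ to maximise
\[ V:=\frac{|\det(\ell_1,\ldots,\ell_k)|}{|\ell_1(t)\cdots\ell_k(t)|}. \]
Since $\mathcal{L}$ contains a basis, $V>0$. By maximality and Cramer's rule, each $\ell/|\ell(t)|$ with $\ell\in\mathcal{L}$ is a linear combination of the $\ell_i/|\ell_i(t)|$ with coefficients in $[-1,1]$. Consider the parallelepiped
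\[ P:=\{t':|\ell_i(t')|\le|\ell_i(t)|/k\text{ for }1\le i\le k\},\qquad|P|=(2/k)^kV^{-1}. \]
Every $t'\in P$ satisfies the hypothesis of \eqref{eq:monotone}, so $\Lambda\le\Lambda(t)$ on $P$.

We claim that there is a Knapp pair $(H,P)$ with $\det H\lesssim\Lambda(t)$. In the commuting case we take $H=(I+A(t)^2)^{1/2}$. If $k=2$, write $P=\{s_1u_1+s_2u_2:|s_1|,|s_2|\le1\}$ and apply Lemma \ref{lem:pair} to $X=A(u_1)$ and $Y=A(u_2)$. As $u_1+cu_2\in P$ for $|c|\le1$, we have $\lambda\le\Lambda(t)$. Twice the matrix given by the lemma is then a suitable $H$.

By the definition of $K_q$, we conclude that $\Lambda(t)^{-(q-2)/4}\lesssim K_q|P|^{-1}\sim K_qV$.
\end{proof}

\begin{remark}
For a well-curved pair and $q=q_0$, a bound of the form \eqref{eq:pointwise}, with a constant depending on the pair, also follows from the factorisation of $\Delta$ into powers of products of two linear forms in \cite[Section 6]{DMV}. It is used there to prove a sublevel set estimate with a logarithmic loss.
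\end{remark}

\section{Flat surfaces}\label{sec:flat}
In this section we prove Theorem \ref{thm:flat}. Thus $k=2$ and the forms are linearly independent. Constants are now allowed to depend on the forms and on auxiliary exponents.

\subsection{Sharpness of the exponent}
By Theorem \ref{thm:general}, $N_q<\infty$ for $q\ge2+4\gamma_*$. Conversely, suppose that $N_q<\infty$ for some $2<q<\infty$, and put $\gamma=(q-2)/4$. Then $K_q<\infty$ by Lemma \ref{lem:knapp}. For $0<2\delta<\varepsilon<1$, estimates \eqref{eq:pointwise} and \eqref{eq:growth} give
\[ \Lambda(t)^{-\gamma-\varepsilon}\le\Lambda(t)^{-\gamma(1-\delta)}\Lambda(t)^{-\varepsilon}\lesssim(1+|t|)^{-\varepsilon}\sum|\ell_1(t)\ell_2(t)|^{-1+\delta}, \]
where the sum is over linearly independent pairs in $\mathcal{L}$. Each term is integrable on $\R^2$, so $\gamma\ge\gamma_*$. Hence $N_q<\infty$ if and only if $q\ge2+4\gamma_*$.

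\subsection{Computation of the exponent}
Fix $\omega\in\mathbb{S}^1$, abbreviate $e_i=e_i(\omega)$, and set
\[ h(b):=\sum_{i=1}^\rho(1-be_i)_+,\qquad\gamma_\omega:=\max_{0\le b\le1}\frac{2-b}{h(b)}. \]
Since $A(\omega)\ne0$, we have $e_1=0$ and $h\ge1$. The function $h$ is constant on $[1,\infty)$, so
\begin{equation}\label{eq:h}
2-b\le\gamma_\omega h(b)\qquad\text{for all }b\ge0.
\end{equation}
Consider the sector $t=\tau(\omega+s\omega^\perp)$ with $\tau>1$ and $|s|<s_0$, where $s_0<1$ is small. On it, $dt=\tau\,d\tau\,ds$. By \eqref{eq:CB} and the definition of the $e_i$,
\[ \Lambda(t)\sim_\omega\max_{0\le j\le\rho}\tau^j|s|^{e_1+\cdots+e_j}=\prod_{i=1}^\rho\max(1,\tau|s|^{e_i}). \]
The last expression equals $\tau^{h(b)}$ when $|s|=\tau^{-b}$. Thus \eqref{eq:h} says that $\Lambda^{\gamma_\omega}\gtrsim_\omega\tau^2|s|$. For $0<2\delta<\varepsilon<1$ it follows that
\[ \Lambda^{-\gamma_\omega-\varepsilon}\lesssim_\omega(\tau^2|s|)^{-1+\delta}\tau^{-\varepsilon}, \]
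which is integrable on the sector.

On the other hand, let $b$ attain the maximum that defines $\gamma_\omega$. The region $2^n<\tau<2^{n+1}$, $|s|<s_02^{-nb}$ has measure $\sim_\omega2^{n(2-b)}$, and $\Lambda\lesssim_\omega2^{nh(b)}$ there. Each of these disjoint regions contributes $\gtrsim_\omega1$ to the integral of $\Lambda^{-\gamma_\omega}$, which therefore diverges.

Finitely many such sectors cover the complement of a bounded set. Hence $\gamma_*=\max_\omega\gamma_\omega$, and Theorem \ref{thm:flat} is proven. \qed

\begin{example}
Suppose that $\Delta\not\equiv0$ has a root of multiplicity $m>d/2$; such a root is real. If its non-zero Smith exponents all equal $1$, the range is $q\ge2+4/(d-m)$. If it has a single non-zero exponent, the range is
\[ q\ge2+\frac{4(2m-1)}{m(d-1)}. \]
For $d=3$, this gives $q\ge16/3$ for $(\xi_1\xi_2,\ \xi_1\xi_3+\xi_2^2)$ and $q\ge5$ for $(\xi_1\xi_2,\ \xi_1^2\pm\xi_3^2)$. Both agree with the necessary conditions recorded by Duncan and Vargas \cite{DuncanVargas}.
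\end{example}

\begin{remark}\label{rem:veronese}
The exponent $2+4\gamma_*$ need not be sharp when $k\ge3$. For $\bm{Q}=(\xi_1^2,2\xi_1\xi_2,\xi_2^2)$ we have $\Lambda\sim1+|t|+|t_1t_3-t_2^2|$, and $|\{\Lambda\le\lambda\}|\sim\lambda^2$ for large $\lambda$. Thus $\gamma_*=2$ and Theorem \ref{thm:general} gives $q\ge10$, while the true critical exponent is $8$; see \cite{BakLee,Oberlin05}.
\end{remark}

\end{document}
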